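\documentclass[secthm,seceqn]{elsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{latexsym}

\newcommand{\defeq}{\stackrel{\rm{def}}{=}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Qbar}{\overline{\bf Q}}
\newcommand{\PP}{{\bf P}^1}
\newcommand{\br}{\mathop{\rm br}\nolimits}


\begin{document}
\begin{frontmatter}
\title{Belyi's Theorem with Ramification Indices at Most Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
It is shown that every algebraic curve over a number field has a Belyi map,
defined over that field, none of whose ramification indices exceeds~$4$.
Whether any absolute bound exists was asked by Bogomolov and Tschinkel.
[See ``Unramified correspondences'', {\em Contemp.\ Math.}\ 300 (2002),
17--25.]  The bound~$4$ is optimal for every curve of genus at least two.
The proof rests on a family of pullbacks of a hypergeometric operator,
which owes its existence to the dihedral entry of the Schwarz list.  It
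follows that every curve over a number field can be glued from equilateral
triangles with at most seven at a vertex, which is also optimal, and that it
is uniformized by a finite-index subgroup of one fixed cocompact arithmetic
group, the triangle group $\Delta(2,3,12)$.
\end{abstract}
\begin{keyword}
Belyi map \sep ramification index \sep hypergeometric equation \sep
pullback \sep Schwarz list \sep triangle group
\MSC 14H57 \sep 11G32 \sep 33C05
\end{keyword}
\end{frontmatter}

\section{Introduction}

A Belyi map on an algebraic curve~$X$ is a nonconstant map
$\beta:X\to\PP$ with no critical values other than $0,1,\infty$.  Belyi's
theorem~\cite{Belyi} says that every curve defined over a number field has
one.  The proof has two stages.  In the first, the critical values of an
arbitrary function on~$X$ are made rational.  In the second, they are
removed one at a time: the four points $0,1,\infty,m/(m+n)$ are sent into
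$\{0,1,\infty\}$ by a constant multiple of $x^m(1-x)^n$.  This map has
ramification indices $m$, $n$ and~$m+n$, and the indices multiply at each
repetition.  So the method gives no bound on the ramification of~$\beta$
that is independent of~$X$.

In 2002, Bogomolov and Tschinkel~\cite[Sec.~1]{BT1} asked whether such a
bound exists.  Is there an integer~$N$ such that every curve over~$\Qbar$
has a Belyi map with all ramification indices at most~$N$?  They observed
that a positive answer would yield a single curve whose unramified covers
dominate all curves over~$\Qbar$.  They treated the analogous problem
over~$\overline{\bf F}_p$, where every point of an elliptic curve is
torsion.  Over~$\Qbar$, they used torsion points to obtain bounded
ramification for a dense set of curves.  Further special configurations of
points were studied in~\cite{BT2,BQ}.  For noncompact Riemann surfaces,
Bishop and Rempe~\cite{BR} constructed Belyi functions of uniformly bounded
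local degree, but their quasiconformal method exploits a flexibility that
compact surfaces lack.  As far as we know, the question has remained open
even for elliptic curves over~$\Q$.

Theorem~\ref{thm:main} answers it: one may take $N=4$.  No smaller value is
possible.  Indeed, if $\beta$ has degree~$d$ and $X$ has genus~$g$, the
Hurwitz formula reads
\begin{equation}
\label{eq:hurwitz}
2g-2=d-\left|\beta^{-1}(\{0,1,\infty\})\right|,
\end{equation}
and if all indices are at most~$3$ the right-hand side is not positive.

Our approach is related to Klein's theory of pullbacks, in the form in which
Maier~\cite{Maier} applied it to the Lam\'e equation,
following~\cite{BD}.  Let $L_{\lambda,\mu,\nu}$ be the hypergeometric
operator with exponent differences $\lambda,\mu,\nu$.  When it is pulled
back by a Belyi map, each exponent difference is multiplied by a
ramification index.  So if an operator with prescribed exponents is known to
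be a pullback, the ramification of the pullback map can be read off from the
exponents, however large its degree.  In~\cite{Maier} this principle is
combined with the Schwarz list of algebraic hypergeometric equations, and
with the cyclic map $x\mapsto x^3$, which turns a singular point of exponent
difference~$1/3$ into an ordinary point.

Our maps can be described in the same terms.  In Lemma~\ref{lem:key}, an
operator with fixed exponents, whose singular points depend on a rational
number~$\sigma$, is exhibited as a pullback of $L_{1/3,1/3,1/3}$.  The
degree of the pullback map grows with the height of~$\sigma$, but its
indices are only $1$, $3$ and~$4$.  Such a pullback requires a certain ratio
of periods to be rational, and period ratios are usually transcendental.
Here the periods satisfy a hypergeometric equation on the Schwarz list, so
their ratio is an algebraic function, and the requirement can be met for
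every~$\sigma$.  A cubic cyclic lift then gives a substitute for
$x^m(1-x)^n$ that is unramified at all four of the points to be moved.

Several ideas are borrowed.  The two-stage plan is Belyi's.  The use
of multiplication on elliptic curves to move points of~$\PP$, at the cost of
only simple ramification, is from~\cite{BT1}.  The description of covers of
Euclidean orbifolds by hypergeometric periods is that of~\cite{DM,Thurston}.
Herrlich and Schmith\"usen~\cite{HS} earlier used constant elliptic factors
in a family of Jacobians to find infinitely many origamis in the family.

The main theorem is proved in Sections \ref{sec:prelims}
and~\ref{sec:key}.  Section~\ref{sec:explicit} gives examples and explains
the role of the Schwarz list.  In Section~\ref{sec:unif} we deduce the
results on triangulations and triangle groups.

\section{Preliminaries}
\label{sec:prelims}

Curves are smooth, projective and geometrically connected.  Points are
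$\Qbar$-points, and a {\em rational point\/} is a point of $\PP(\Q)$.  For
a nonconstant map~$h$, let $e_h(p)$ be its ramification index at~$p$, and
let $\br(h)$ be its set of critical values.  Then
\begin{equation}
\label{eq:chain}
e_{g\circ h}(p)=e_g(h(p))\,e_h(p),\qquad
\br(g\circ h)=g(\br(h))\cup\br(g).
\end{equation}
We write $\mu_3=\{1,\omega,\omega^2\}$ for the cube roots of unity, and $v$
for the $3$-adic valuation on~$\Q$.  The congruence $a\equiv b\pmod3$ means
$v(a-b)\ge1$.

\begin{defn}
A nonconstant map is {\em mild\/} if all its ramification indices are at
most~$4$.  A finite set $S\subset\PP(\Qbar)$ is {\em contractible\/} if
there is a mild Belyi map $\beta\in\Q(x)$ that is unramified on~$S$ and
satisfies $\beta(S)\subset\{0,1,\infty\}$.  Such a~$\beta$ is said to
contract~$S$.
\end{defn}

Contractibility passes to subsets and is invariant under
${\it PGL}(2,\Q)$.  Any three rational points form a contractible set.

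\begin{lem}
\label{lem:compose}
Let $h\in\Q(x)$ be mild and unramified on~$S$.  If $h(S)\cup\br(h)$ is
contractible, so is~$S$.
\end{lem}
\begin{pf}
Let $\beta$ contract $h(S)\cup\br(h)$.  At each point~$p$, at least one of
$e_h(p)$ and $e_\beta(h(p))$ equals~$1$, and on~$S$ both do.
By~(\ref{eq:chain}), $\beta\circ h$ contracts~$S$. \qed
\end{pf}

Let $D=\{p_0,p_1,p_2,p_3\}$ be a set of four rational points.  Choose the
coordinate so that $p_0=\infty$, and let $E_D$ be the elliptic curve
$Y^2=\prod_{i=1}^3(x-p_i)$.  For $N\ge1$, the Latt\`es map
$\Lambda_N\in\Q(x)$ is defined by $\Lambda_N\circ x=x\circ[N]$.  A point
of~$\PP$ will be called torsion for~$D$ if the points of~$E_D$ above it are
torsion, and its order is then their order.

\begin{lem}
\label{lem:lattes}
Let $N$ be even.  Then $\Lambda_N$ has indices at most~$2$, is unramified
on~$D$, and satisfies $\br(\Lambda_N)\subset D$.  It sends~$D$, and every
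torsion point of order dividing~$N$, to~$p_0$.  If $p$ is not torsion, then
$\Lambda_N$ is unramified at~$p$, and the points $\Lambda_N(p)$,
$N=2,4,\ldots$, are distinct.
\end{lem}
\begin{pf}
The map $[N]$ is unramified, and $x$ has index~$2$ on $E_D[2]$ and index~$1$
elsewhere.  So $\Lambda_N$ has index~$2$ at $x(P)$ if $[N]P\in E_D[2]$ and
$P\notin E_D[2]$, and index~$1$ otherwise.  For $P$ of infinite order,
$[N]P=\pm[N']P$ forces $N=N'$.  All the claims follow. \qed
\end{pf}

For sets of four points, Lemma~\ref{lem:compose} can therefore be relaxed.

\begin{lem}
\label{lem:relax}
Let $D$ be a set of four rational points.  Suppose that $h\in\Q(x)$ is mild,
has index at most~$2$ at each point of~$D$, and has index~$1$ at one of
them.  If $h(D)\cup\br(h)$ is contractible, so is~$D$.
\end{lem}
\begin{pf}
Take $p_0$ to be a point of~$D$ at which $h$ is unramified.  By
Lemma~\ref{lem:lattes}, $h\circ\Lambda_2$ is mild and unramified on~$D$.
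Its critical values, and its values on~$D$, lie in $h(D)\cup\br(h)$.  Apply
Lemma~\ref{lem:compose}. \qed
\end{pf}

The next lemma replaces the first stage of Belyi's proof.  Minimal
polynomials cannot be used as maps, since they are highly ramified at
infinity.

\begin{lem}
\label{lem:rational}
For each nonempty finite $S\subset\PP(\Qbar)$ there is a $g\in\Q(x)$ with
indices at most~$2$, such that $g$ is unramified on~$S$, $g(S)$ is a single
rational point, and $\br(g)\subset\PP(\Q)$.
\end{lem}
\begin{pf}
We first prove the following.
\begin{quote}
$(*)$ Let $M\in\Q[x]$ be squarefree of degree $n\ge2$, and let $S'$ be a
finite set of points.  There is a $g_1\in\Q(x)$ with indices at most~$2$,
unramified on~$S'$, which has a simple pole at each root of~$M$, and whose
critical points all have degree less than~$n$ over~$\Q$.
\end{quote}
Let $\mathcal V$ be the space of polynomials over~$\Qbar$ of degree less
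than~$n$.  For $P\in\mathcal V$ put $W(P)\defeq P'M-PM'$, so that
$(P/M)'=W(P)/M^2$.  The linear map~$W$ is injective, and
$\deg W(P)\le2n-2$.  The polynomials $W(1)=-M'$ and $W(x)=M-xM'$ have no
common root, and $W(x^{n-1})$ has degree $2n-2$.  So $W({\mathcal V})$ is a
linear system on~$\PP$ without base points.  By Bertini's theorem, there is
a nonempty open cone $U\subset\mathcal V$ such that for $P\in U$, $W(P)$ has
$2n-2$ distinct roots, none of which lies in~$S'$ or is a root of~$M$.  For
such~$P$ the function $P/M$ has degree~$n$.  By the Hurwitz formula, the
roots of $W(P)$ are all its critical points, and each has index~$2$.

Fix $P_0\in U$.  The linear forms $P\mapsto W(P)(r)$, where $r$ runs over
the roots of $W(P_0)$, have common kernel $\Qbar P_0$.  Hence $n-1$ of them
are independent.  Consider the tuples $(r_1,\ldots,r_{n-1})$ for which the
equations $W(P)(r_i)=0$ are independent and have a solution in~$U$.  They
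form a Zariski open set, which we have just seen to be nonempty, so it
contains a tuple of rational numbers.  These are distinct, and the solution
$P$ may be taken in $\Q[x]$.  The other critical points of $g_1=P/M$ are the
roots of a polynomial in $\Q[x]$ of degree $n-1$.  This proves~$(*)$.

Now enlarge $S$ and change the coordinate, so that $S$ is the set of roots
of a squarefree $M\in\Q[x]$ of degree at least~$2$.  By~$(*)$ there is
a~$g$ with all the required properties, except perhaps the last.  Suppose
that the Galois-stable set $S'=g(S)\cup\br(g)$ contains an irrational point.
Choose one of maximal degree~$n$, apply $(*)$ to its minimal polynomial
and~$S'$, and replace $g$ by $g_1\circ g$.  The other properties are
preserved, since $g_1$ is unramified on~$S'$.  The new set
$g_1(S')\cup\br(g_1)$ has no point of degree greater than~$n$, and fewer
points of degree~$n$ than $S'$~has.  So the process terminates. \qed
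\end{pf}

Five fixed maps of low degree will be needed.  Four of them, labelled by
their degrees, are
\begin{eqnarray*}
h_2&\defeq&-\frac{(x-1)(x-4)}{x}
   =1-\frac{(x-2)^2}{x}=9-\frac{(x+2)^2}{x},\\
h_3&\defeq&-\frac{x(x-9)^2}{27(x-1)^2}=1-\frac{(x+3)^3}{27(x-1)^2},\\
h_4&\defeq&\frac{x(x^3+8)}{4(x^3-1)}=1+\frac{(x^2-2x-2)^2}{4(x^3-1)},\\
h_5&\defeq&\frac{x(x^2+190x-1215)^2}{(5x+27)^4}
   =1-\frac{(81-x)^3(1-x)^2}{(5x+27)^4}.
\end{eqnarray*}
Note that $h_4(\omega x)=\omega h_4(x)$.  The fifth is a form over~$\Q$ of
the cyclic map~$x^3$, namely
\begin{equation}
\label{eq:kappa}
\kappa\defeq\frac{x^3+3x^2-6x+1}{x^3-6x^2+3x+1}
=\zeta+\frac{(1-\zeta)(x+\zeta)^3}{x^3-6x^2+3x+1},
\qquad\zeta=\omega,\omega^2.
\end{equation}
It satisfies $\kappa^{-1}(1)=\{0,1,\infty\}$.  These identities are checked
by expansion.  They exhibit the ramification listed in
Table~\ref{tab:maps}, and by the Hurwitz formula there is no other.  Belyi
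maps such as $h_3$ and~$h_5$ are familiar from reductions of Heun equations
to hypergeometric ones~\cite{VF}.

\begin{table}
\caption{The auxiliary maps.}
\label{tab:maps}
\begin{center}
\begin{tabular}{c|l|l}
\hline
Map & Critical values & Indices above them\\
\hline
$h_2$ & $1,\ 9$ & $(2),\ (2)$\\
$h_3$ & $0,\ 1,\ \infty$ & $(2,1),\ (3),\ (2,1)$\\
$h_4$ & $1,\ \omega,\ \omega^2$ & $(2,2),\ (2,2),\ (2,2)$\\
$h_5$ & $0,\ 1,\ \infty$ & $(2,2,1),\ (3,2),\ (4,1)$\\
$\kappa$ & $\omega,\ \omega^2$ & $(3),\ (3)$\\
\hline
\end{tabular}
\end{center}
\end{table}

\section{Key Results}
\label{sec:key}

\begin{thm}
\label{thm:main}
Every finite subset of $\PP(\Qbar)$ is contractible.  If $X$ is a curve
over a number field~$k$, and $S$ is a finite set of points of~$X$, there is
a Belyi map $\beta\in k(X)$ with all ramification indices at most~$4$, which
is unramified on~$S$ and maps $S$ into $\{0,1,\infty\}$.
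\end{thm}

\begin{pf}
Proposition~\ref{prop:four} below states that any four rational points form
a contractible set.  Granting this, we prove:
\begin{quote}
$(**)$ Let $A$ be a set of three rational points, and $S'$ a finite set of
rational points.  There is a mild Belyi map in $\Q(x)$ that sends $A\cup S'$
into $\{0,1,\infty\}$, has index~$1$ on~$A$, and has index at most~$2$
on~$S'$.
\end{quote}
The proof is by induction on $|S'\setminus A|$.  If this number is zero, a
M\"obius transformation will do.  Otherwise, adjoin one point of
$S'\setminus A$ to~$A$, obtaining a set~$D$ of four points, and let
$\beta_D$ contract~$D$.  Write $S'\setminus D=S_1\cup S_2$, where $S_1$
consists of the points that are torsion for~$D$ and $S_2$ of the others.  By
Lemma~\ref{lem:lattes} there is an even~$N$, divisible by the orders of all
points of~$S_1$, such that $\Lambda_N(S_2)$ avoids the finite set
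$\beta_D^{-1}(\{0,1,\infty\})$.

Put $h=\beta_D\circ\Lambda_N$.  Since $\beta_D$ is unramified on
$D\supset\br(\Lambda_N)$, $h$~is a mild Belyi map.  It sends $D\cup S_1$
into $\{0,1,\infty\}$, has index~$1$ on $D\cup S_2$, and has index at
most~$2$ on~$S_1$.  The inductive hypothesis, applied to $\{0,1,\infty\}$
and $h(S_2)$, supplies a map~$\beta'$.  As $\beta'$ is unramified on
$\{0,1,\infty\}$, the composite $\beta'\circ h$ has the properties required
in~$(**)$.

Now let $S\subset\PP(\Qbar)$ be finite and nonempty, and take $g$ from
Lemma~\ref{lem:rational}.  Apply $(**)$ with $A\supset g(S)$ and
$S'=\br(g)$, obtaining~$\beta$.  The index of $\beta\circ g$ is at most
$2\cdot2$ at a critical point of~$g$, at most~$4$ at any other point, and
$1$ on~$S$.  So $\beta\circ g$ contracts~$S$.

Finally, let $S\subset X(\Qbar)$ be finite.  There is an $f\in k(X)$ with
indices at most~$2$ that is unramified on~$S$.  Indeed, the sections of a
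line bundle of sufficiently large degree surject onto the $2$-jets at each
point.  For a pair of sections, having a common zero at a given point, or
dependent $2$-jets there, is a condition of codimension two.  Having
dependent $1$-jets at a point of~$S$ is a condition of codimension one.  So
$f$ may be taken to be the ratio of a general pair of sections defined
over~$k$.  If $\beta$ contracts $f(S)\cup\br(f)$, then $\beta\circ f$ is the
required map. \qed
\end{pf}

It remains to contract four rational points.  The following lemma is the
heart of the matter.  It moves any of an infinite family of configurations
into the fixed set
\begin{equation}
B\defeq\{0,\infty\}\cup\mu_3 .
\end{equation}

\begin{lem}
\label{lem:key}
Let $\sigma\in\Q$ satisfy $\sigma\equiv-1\pmod3$.  There is a map
$\Psi_\sigma\in\Q(z)$, with indices in $\{1,3,4\}$ and
$\br(\Psi_\sigma)\subset B$, which is unramified on $\mu_3\cup\{\sigma\}$
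and sends this set into~$\mu_3$.
\end{lem}

\begin{pf}
Write $\sigma=m/n$ with coprime integers $m,n$.  By hypothesis, their common
sign may be chosen so that
\begin{equation}
\label{eq:cong}
m+n\equiv0,\qquad m-n\equiv1\pmod3.
\end{equation}
Put $c=\sigma^3$.  Since $c\ne0,1$, the six points
$0,\infty,1,c,\pm\sqrt c$ are distinct.

Let $E$ be the equianharmonic elliptic curve $t(1-t)=V^3$, with origin~$O$
at infinity and invariant differential $\eta=dt/V^2$.  Negation on~$E$ is
$(t,V)\mapsto(1-t,V)$, and $T=(0,0)$ has order~$3$.  The group automorphism
$\gamma:(t,V)\mapsto(t,\omega V)$ has fixed points $O,T,-T$.  The quotient
map $t:E\to\PP$ sends them to $\infty,0,1$, with index~$3$, and is
unramified elsewhere.

Let $Z$ be the curve over~$\Q$ with function field given by
\begin{equation}
V^3=\frac{y(y-1)(y-c)}{(y^2-c)^2}.
\end{equation}
The map $y:Z\to\PP$ is the quotient by $V\mapsto\omega V$, which we also
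call~$\gamma$.  It is totally ramified over the six points above, and
unramified elsewhere.  Define
\begin{eqnarray*}
t_1&\defeq&\frac{y(y-1)}{y^2-c}=1-\frac{y-c}{y^2-c},\\
t_2&\defeq&\frac{y(y-c)}{y^2-c}=1-\frac{c(y-1)}{y^2-c}.
\end{eqnarray*}
Then $t_1(1-t_1)=V^3$ and $t_2(1-t_2)=(\sigma V)^3$.  So $P_1=(t_1,V)$ and
$P_2=(t_2,\sigma V)$ are maps $Z\to E$, defined over~$\Q$, that commute
with~$\gamma$.  Differentiation gives
\begin{equation}
P_1^*\eta=\frac{(y^2-2cy+c)\,dy}{(y^2-c)^2V^2},\qquad
P_2^*\eta=\frac{\sigma\,(y^2-2y+c)\,dy}{(y^2-c)^2V^2}.
\end{equation}
Using the group law on~$E$, put
\begin{equation}
F\defeq[m]P_1-[n]P_2:Z\to E.
\end{equation}
Pullback of~$\eta$ is additive~\cite[Sec.~III.5]{Silverman}, and
$n\sigma=m$.  Therefore
\begin{equation}
\label{eq:form}
F^*\eta=\frac{2m(1-c)\,y\,dy}{(y^2-c)^2V^2}.
\end{equation}
In particular, $F$ is nonconstant.  At the points of~$Z$ over
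$y=0,\infty,1,c$, the function~$V$ has a simple zero, and at those over
$\pm\sqrt c$ it has a double pole.  It follows that (\ref{eq:form}) has a
triple zero at each of the points over $y=0$ and $y=\infty$, and no other
zero.  So $F$ has index~$4$ at these two points and is unramified elsewhere.

Since $F$ commutes with~$\gamma$, there is a $\varphi\in\Q(y)$ with
$t\circ F=\varphi\circ y$.  For every point $p$ of~$Z$,
\begin{equation}
\label{eq:indices}
e_\varphi(y(p))\,e_y(p)=e_t(F(p))\,e_F(p).
\end{equation}
At the six fixed points of~$\gamma$, the formulas for $t_1,t_2$ and the
congruences~(\ref{eq:cong}) give the following values.
\begin{displaymath}
\begin{array}{c|ccccc}
y&0&\infty&1&c&\pm\sqrt c\\
\hline
P_1&T&-T&T&-T&O\\
P_2&T&-T&-T&T&O\\
F&T&-T&O&O&O\\
\varphi&0&1&\infty&\infty&\infty
\end{array}
\end{displaymath}
At these points (\ref{eq:indices}) reads $e_\varphi=e_F$, and at all others
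it reads $e_\varphi=e_t$.  Hence $\varphi$ is a Belyi map.  It has index~$4$
at $0,\infty$, index~$1$ at $1,c,\pm\sqrt c$, and index~$3$ at every other
point of $\varphi^{-1}(\{0,1,\infty\})$.

Put $f=\varphi/(\varphi-1)$, which is a Belyi map with the same indices.  It
has a zero of order~$4$ at $y=0$ and a pole of order~$4$ at $y=\infty$, and
its other zeros and poles have order~$3$.  So $f=C\,yR(y)^3$, with
$C\in\Q^\times$ and $R\in\Q(y)$.  Since $f(1)=1$, the constant $C$ is a
cube, and we may take $C=1$.  Define
\begin{equation}
\label{eq:lift}
\Psi_\sigma(z)\defeq z\,R(z^3),\qquad\mbox{so that}\qquad
\Psi_\sigma(z)^3=f(z^3).
\end{equation}
Compare indices on the two sides of the last equation.  At $z=0,\infty$ we
get $3e_{\Psi_\sigma}=4\cdot3$, and at any other zero or pole
of~$\Psi_\sigma$ we get $3e_{\Psi_\sigma}=3$.  At all remaining points,
$e_{\Psi_\sigma}(z)=e_f(z^3)$.  This is $1$ or~$3$, and it is $3$ only if
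$f(z^3)=1$, i.e., only if $\Psi_\sigma(z)\in\mu_3$.  Finally, if
$z\in\mu_3\cup\{\sigma\}$ then $z^3\in\{1,c\}$, where $f$ is unramified and
takes the value~$1$. \qed
\end{pf}

\begin{lem}
\label{lem:B}
The set $B$ is contractible.
\end{lem}
\begin{pf}
The mild Belyi map $h_3$ has index~$1$ at $0,\infty$ and index~$2$ at $1,9$,
and it sends these points into $\{0,\infty\}$.  By Lemma~\ref{lem:relax},
$\{0,1,9,\infty\}$ is contractible.

The map $h_2$ is unramified on $\{0,1,4,\infty\}$, sends it into
$\{0,\infty\}$, and has critical values $1,9$.  By Lemma~\ref{lem:compose},
$\{0,1,4,\infty\}$ is contractible.

Let $q(x)=(x+1)^2/x$.  Both $q$ and~$h_4$ have indices at most~$2$, so
$q\circ h_4$ is mild.  The map $h_4$ is unramified on~$B$ and sends it to
$\{0,\infty\}$, where $q$ has simple poles.  Moreover,
$\br(q\circ h_4)=q(\mu_3)\cup\br(q)=\{0,1,4\}$.  By Lemma~\ref{lem:compose},
$B$ is contractible. \qed
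\end{pf}

The congruence in Lemma~\ref{lem:key} is removed by means of~$h_5$, which
is $3$-adically expanding near its fixed point $x=0$.

\begin{prop}
\label{prop:four}
For every $\lambda\in\Q\setminus\{0,1\}$, the set
$D_\lambda\defeq\{0,1,\lambda,\infty\}$ is contractible.
\end{prop}

\begin{pf}
We may replace $\lambda$ at will by $1-\lambda$, $1/\lambda$ or
$\lambda/(\lambda-1)$, since the corresponding sets are equivalent under
${\it PGL}(2,\Q)$.  There are five cases.

{\em Case 1:} $\lambda\equiv-1\pmod3$.  Write $\lambda=-1+3u$ with
$v(u)\ge0$.  Then
\begin{displaymath}
\sigma\defeq\kappa(\lambda)=-\frac{1-3u+3u^3}{1-6u+9u^2-3u^3}\equiv-1\pmod3.
\end{displaymath}
By Lemmas \ref{lem:compose}, \ref{lem:key} and~\ref{lem:B}, the set
$\mu_3\cup\{\sigma\}$ is contractible.  This set is
$\kappa(D_\lambda)\cup\br(\kappa)$.  The critical points of~$\kappa$ are
irrational, so $\kappa$ is unramified on~$D_\lambda$, and
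Lemma~\ref{lem:compose} applies again.

Before going on, note that the rational critical points of~$h_5$ are $1$,
$81$ and $-27/5$, and that $h_5$ has indices $1,2,1$ at $0,1,\infty$.  So by
Lemma~\ref{lem:relax}, if $\lambda\ne81,-27/5$ and $D_{h_5(\lambda)}$ is
contractible, then $D_\lambda$ is contractible.

{\em Case 2:} $v(\lambda)=4$.  Write $\lambda=81u$.  Replacing $\lambda$ by
$\lambda/(\lambda-1)$ changes the sign of~$u$ modulo~$3$, so we may assume
$u\equiv-1\pmod3$.  Then $\lambda\ne81,-27/5$, and
\begin{displaymath}
h_5(\lambda)=1-\frac{(1-u)^3(1-81u)^2}{(1+15u)^4}\equiv1-8\equiv-1\pmod3.
\end{displaymath}
This reduces the claim to Case~1.

{\em Case 3:} $v(\lambda)$ is even and at least~$6$.  Since
$1215=3^5\cdot5$, we have $v(\lambda^2+190\lambda-1215)=5$, while
$v(5\lambda+27)=3$.  Hence $v(h_5(\lambda))=v(\lambda)-2$.  By induction,
the claim reduces to Case~2.

{\em Case 4:} $v(\lambda)>0$.  By Cases 2 and~3, $D_{\lambda^4}$ is
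contractible.  Lemma~\ref{lem:relax}, applied twice with $h(x)=x^2$, shows
that $D_{\lambda^2}$ and $D_\lambda$ are contractible.

{\em Case 5:} $v(\lambda)<0$, or $\lambda\equiv1\pmod3$.  Replace $\lambda$
by $1/\lambda$ or $1-\lambda$, respectively, and use Case~4. \qed
\end{pf}

This completes the proof of Theorem~\ref{thm:main}.
Together with~(\ref{eq:hurwitz}), it gives the following.

\begin{cor}
Let $X$ be a curve over~$\Qbar$ of genus at least two.  The minimum, over
all Belyi maps on~$X$, of the largest ramification index is exactly~$4$.
\end{cor}

\section{Explicit Formulas}
\label{sec:explicit}

The map $\Psi_\sigma$ can be computed from the addition law on~$E$.  Its
degree is unbounded, as the following proposition shows.

\begin{prop}
\label{prop:degree}
If $\sigma=m/n$ in lowest terms, the map constructed in Lemma~\ref{lem:key}
has degree $2(m^2+n^2)$.
\end{prop}
\begin{pf}
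The maps $\Psi_\sigma$, $f$, $\varphi$ and $F$ have the same degree, and
$P_1,P_2$ have degree~$2$.  The substitution $y\mapsto c(y-1)/(y-c)$ fixes
$t_1$ and takes $t_2$ to $1-t_2$.  Together with $V\mapsto V$, it defines an
involution of~$Z$ that fixes $P_1$ and negates~$P_2$.  So the two maps
$[m]P_1\pm[n]P_2$ have the same degree.  As the degree is a quadratic form
on the group of maps $Z\to E$, this common degree is $2m^2+2n^2$. \qed
\end{pf}

The two smallest cases can be checked without reference to the proof.  For
$\sigma=-1$, the map $z^4$ has the properties stated in
Lemma~\ref{lem:key}.  For $\sigma=2$, they are possessed by
\begin{eqnarray}
\Psi(z)&=&\frac{z^4(z^6-8z^3+14)}{7z^6-32z^3+32}\\
&=&1+\frac{(z-1)(z-2)(z^2-2)(z^2+z+2)^3}{7z^6-32z^3+32}.\nonumber
\end{eqnarray}
Since $\Psi(\omega z)=\omega\Psi(z)$, each point of~$\mu_3$ has two
preimages of index~$3$.  With the points $z=0,\infty$ of index~$4$, these
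account for all the ramification of a map of degree~$10$.

We now interpret the construction in terms of pullbacks; nothing in this paragraph is
needed for the proofs.  By the rule for exponents in~\cite[Sec.~2]{Maier},
$\varphi$ pulls $L_{1/3,1/3,1/3}$ back to an operator with exponent
difference $1/3$ at $1,c,\pm\sqrt c$ and $4/3$ at $0,\infty$, and with no
other singular point.  A ratio of solutions of this operator is the integral
of~(\ref{eq:form}).  In the variable $r=y+c/y$, that form is a constant
multiple of
\begin{equation}
(r-1-c)^{-2/3}\,(r^2-4c)^{-5/6}\,dr.
\end{equation}
Its periods are Euler integrals.  As functions of the cross-ratio of the
four branch points, they satisfy a hypergeometric equation with exponent
differences $1/2,1/2,2/3$.  This belongs to Case~I of the Schwarz list, with
dihedral projective monodromy of order~$6$.  Accordingly the period ratio is
algebraic: it is the cube root of~$c$, up to a M\"obius transformation.  The
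substitution $c=\sigma^3$ with $\sigma$ rational puts all the periods in a
lattice, and that is the condition for the operator to be a pullback.

\section{Uniformization}
\label{sec:unif}

Belyi's theorem has well-known reformulations in terms of Fuchsian groups
and of equilateral triangles~\cite{JW,VS}.  Let ${\bf H}$ be the upper half
plane, and let $J:X\to\PP$ be a map with critical values in
$\{0,1728,\infty\}$, all of whose indices over~$0$ equal~$3$ and all of
whose indices over~$1728$ equal~$2$.  Then $X({\bf C})$ is the
compactification of ${\bf H}/\Gamma$, for a torsion-free subgroup $\Gamma$
of finite index in ${\it PSL}(2,{\bf Z})$.  It is also conformally
equivalent to a surface obtained from equilateral triangles by gluing their
edges in pairs.  (Two edges of one triangle may be glued together.)  The
cusp widths of~$\Gamma$, and the degrees of the vertices, are the orders of
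the poles of~$J$.  If these orders all divide $N\ge7$, then $X({\bf C})$ is
moreover the quotient of~${\bf H}$ by a finite-index subgroup of the
triangle group $\Delta(2,3,N)$; this subgroup may have torsion.

Theorem~\ref{thm:main} makes each of these statements uniform in~$X$.

\begin{thm}
\label{thm:unif}
Let $X$ be a curve over a number field.
\begin{enumerate}
\item $X({\bf C})$ is the compactification of ${\bf H}/\Gamma$ for a
torsion-free finite-index subgroup $\Gamma$ of ${\it PSL}(2,{\bf Z})$ whose
cusp widths lie in $\{1,2,3,4,7\}$.  It can be glued from equilateral
triangles with at most seven meeting at any vertex.  If $X$ has genus at
least two, seven cannot be replaced by six.
\item $X({\bf C})$ is isomorphic to ${\bf H}/\Gamma$ for a finite-index
subgroup $\Gamma$ of $\Delta(2,3,12)$.
\end{enumerate}
\end{thm}

\begin{pf}
Let $\beta$ be a mild Belyi map on~$X$, and put $w=\kappa\circ\beta$.
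By~(\ref{eq:kappa}), $\br(w)\subset\mu_3$.  The indices of~$w$ over~$1$ are
at most~$4$, and those over $\omega,\omega^2$ all equal~$3$.  We compose $w$
with the classical modular coverings of levels $7$ and~$4$,
\begin{eqnarray*}
j_7(s)&=&\frac{(s^2+13s+49)(s^2+5s+1)^3}{s}\\
 &=&1728+\frac{(s^4+14s^3+63s^2+70s-7)^2}{s},\\
j_4(s)&=&\frac{(s^2+16s+16)^3}{s(s+16)}
 =1728+\frac{(s+8)^2(s^2+16s-8)^2}{s(s+16)}.
\end{eqnarray*}
Their critical values are $0,1728,\infty$.

For the first part, let $s=49(w-1)/(11-2w)$ and $J=j_7(s)$.  The values
$w=\omega,\omega^2$ go to the roots of $s^2+13s+49$, which are the two
simple zeros of~$j_7$.  So all indices of~$J$ over~$0$ equal~$3$, and all
those over~$1728$ equal~$2$.  The value $w=1$ goes to the simple pole $s=0$,
and the other pole of~$j_7$ has order~$7$.  Hence the poles of~$J$ have
orders in $\{1,2,3,4,7\}$.  If $X$ had a triangulation with all vertex
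degrees at most~$6$, Euler's formula would force its genus to be at most
one.

For the second part, let $s$ be the M\"obius function of~$w$ that takes
$1,\omega,\omega^2$ to $0,-16,\infty$, and let $J=j_4(s)$.  These three
points are the poles of~$j_4$, of orders $1,1,4$.  So the poles of~$J$ have
orders in $\{1,2,3,4,12\}$, and its indices over $0$ and~$1728$ are those
of~$j_4$, namely $3$ and~$2$. \qed
\end{pf}

The group $\Delta(2,3,12)$ is cocompact, and it is
arithmetic~\cite{Takeuchi}.  Conversely, the quotient of~${\bf H}$ by a
finite-index subgroup of a cocompact triangle group carries a Belyi map, and
so is defined over a number field.  Thus the curves over~$\Qbar$ are exactly
the quotients of~${\bf H}$ by the finite-index subgroups of this one group.
We do not know whether the same is true of $\Delta(2,3,7)$.  Our method does
not decide this, because its maps have indices $3$ and~$4$ in the same
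fiber.

\end{document}
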